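\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\OO}{{\cal O}}
\newcommand{\ord}{\mathop{\rm ord}\nolimits}
\newcommand{\mult}{\mathop{\rm mult}\nolimits}
\newcommand{\lct}{\mathop{\rm lct}\nolimits}
\newcommand{\Sing}{\mathop{\rm Sing}}

\begin{document}

\begin{center}
\Large \bf A criterion of birational superrigidity\\
for smooth varieties with a pencil\\
of Fano complete intersections
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.7cm}

\begin{quote}
{\small Let $V/\PP^1$ be any fibration, with smooth total space, into
Fano complete intersections of index 1 and dimension $M\geq 6k+15$ in
$\PP^{M+k}$. We show that it is birationally superrigid if and only if
$-K_V$ is not in the interior of the movable cone. No condition of
general position is imposed on the fibers or their singularities, and
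no $K^2$-condition is assumed. Maximal singularities in the fibers do
occur; we control them by the semipositivity of direct images.

Bibliography: 17 titles.}
\end{quote}

\section*{Introduction}

{\bf 0.1. Fano complete intersections.} We work over ${\mathbb C}$.
Let $k\geq 1$ and $d_1,\dots,d_k\geq 2$ be integers, and put
$$
N=d_1+\dots+d_k,\qquad M=N-k,\qquad \PP=\PP^N .
$$
A {\it Fano complete intersection} is an arbitrary $M$-dimensional
subscheme $F\subset\PP$ cut out by $k$ forms of degrees
$d_1,\dots,d_k$. Its anticanonical class is the hyperplane class.

For $k\geq 2$ and $M\geq 2k+1$, Pukhlikov [2] proved that a smooth $F$
is birationally superrigid if it is {\it regular}. This means that at
each point the homogeneous components of the equations, with the last
one omitted, form a regular sequence. Regularity was later shown to be
unnecessary by Suzuki [4] for certain multidegrees and by Zhuang [5]
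for $M\geq 10k$; smooth hypersurfaces had been treated by de Fernex
[3]. The subject of this paper is the corresponding problem for
one-parameter families.\vspace{0.3cm}

{\bf 0.2. Fano fiber spaces.} Let $V$ be a smooth projective variety
and $\pi\colon V\to\PP^1$ a morphism, every scheme fiber $F_t$ of which
is isomorphic to a Fano complete intersection of type
$(d_1,\dots,d_k)$, with $M\geq 3$. We call $V$ a {\it smooth variety
with a pencil of Fano complete intersections}. Then
$\mathop{\rm Pic}V={\mathbb Z}K_V\oplus{\mathbb Z}F$, where $F$ is the
class of a fiber (Sec. 2.1).

Let $A^1_{\rm mov}V$ be the closed cone spanned by the movable classes.
The {\it $K$-condition} is
$$
-K_V\not\in\mathop{\rm Int}A^1_{\rm mov}V .
$$
Equivalently, $l\geq 0$ for every movable linear system
$\Sigma\subset|-nK_V+lF|$.

The {\it threshold of canonical adjunction} $c(\Sigma)$ is the supremum
of those $\varepsilon\geq 0$ for which $D+\varepsilon K_V$,
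$D\in\Sigma$, is pseudoeffective. The {\it virtual threshold}
$c_{\rm virt}(\Sigma)$ is the infimum of the thresholds of the strict
transforms of $\Sigma$ on smooth projective models $\widetilde V\to V$.
The fiber space $V/\PP^1$ is {\it birationally superrigid} if every
birational map from $V$ to a Mori fiber space $V'/S'$ covers an
isomorphism $\PP^1\to S'$ and induces an isomorphism of the generic
fibers. (In [1] this term refers to the equality $c_{\rm virt}=c$ for
all movable systems. We prove both properties.)

Theorem 1 of Pukhlikov's paper [1] assumes that $k\geq 2$,
$M\geq 2k+1$, that every fiber is regular (in particular, has only
non-degenerate quadratic singularities), and that $V$ satisfies the
$K^2$-condition of depth 2, a restriction on effective cycles of
codimension two. It concludes that $c_{\rm virt}(\Sigma)=c(\Sigma)=n$
whenever $l\geq 0$, so that the $K$-condition gives superrigidity.

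The later papers [6--8] allow a base of higher dimension and some
singularities of $V$. They treat hypersurfaces, the case $k=2$ with
$\max d_i\geq 27$, and the case $k\geq 3$ with $M$ above a bound of
order $10k^2$. They too require every fiber to satisfy conditions of
general position, which force its global log canonical threshold to be
1. In [7, Conjecture 0.1] Pukhlikov conjectures that superrigidity of
the general fiber and the $K$-condition (stated there in a stronger
form, for the pseudoeffective cone) should be enough.

Our main result needs neither general position nor the $K^2$-condition.

{\bf Theorem 1.} {\it Let $V/\PP^1$ be any smooth variety with a pencil
of Fano complete intersections, and let $M\geq 6k+15$.

{\rm (i)} The fiber space $V/\PP^1$ is birationally superrigid if and
only if it satisfies the $K$-condition.

{\rm (ii)} If the $K$-condition holds, then
$c_{\rm virt}(\Sigma)=c(\Sigma)=n$ for every movable system
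$\Sigma\subset|-nK_V+lF|$.

{\rm (iii)} If $M\geq 7k+21$, then the same equalities hold for every
movable system with $l\geq 0$, whether or not the $K$-condition holds.}

{\bf Corollary 1.} {\it Let $M\geq 6k+15$ and let $V$ satisfy the
$K$-condition. Then, up to birational equivalence, $\pi$ is the only
non-trivial fibration of $V$ into varieties of negative Kodaira
dimension. In particular, $V$ is not rational. Moreover,
$\mathop{\rm Bir}V=\mathop{\rm Aut}V$.}

It is natural to expect the criterion (i) for all $M\geq 2k+1$. We do
not prove this. Apart from the cases in Sec. 3.2, the range
$2k+1\leq M<6k+15$ is left open, and there our theorem does not
supersede [1].\vspace{0.3cm}

{\bf 0.3. Explicit constructions.} For the families of [1, Sec. 0.3]
the criterion gives a complete answer. Let
$0=a_0\leq\dots\leq a_N$ and $b_1,\dots,b_k\geq 0$ be integers, and let
$X=\PP(\bigoplus\OO_{\PP^1}(a_i))$, with tautological class $L$. Let
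$V\subset X$ be a smooth complete intersection of divisors of the
classes $d_iL+b_iF$. Put
$$
a_X=\sum a_i,\quad b_X=\sum b_i,\quad \sigma=a_X+b_X,\quad
d=\prod d_i,\quad h=a_X+\sum\frac{b_i}{d_i}.
$$
On $V$ the system $|L|$ is free, and
$$
-K_V=L-(\sigma-2)F,\qquad (L^M\cdot F)=d,\qquad L^{M+1}=dh .
$$

{\bf Proposition 0.1.} {\it Let $M\geq 6k+15$. If $\sigma\geq 3$, then
$V/\PP^1$ is birationally superrigid. If $\sigma\leq 1$, it is not. If
$\sigma=2$, it is superrigid exactly when the morphism given by
$|-K_V|$ contracts a divisor.}

{\bf Proof.} We must decide when the $K$-condition holds. For
$\sigma\leq 1$ it fails, because $-K_V$ is ample.

For $\sigma=2$ the class $-K_V=L$ is free and big. A divisor contracted
by $|L|$ is a fixed component of every system $|nL+lF|$ with $l<0$. If
no divisor is contracted, then for $n\gg 0$ the base locus of $|nL-F|$
lies in the exceptional locus, so this system is movable.

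Let $\sigma\geq 3$, and suppose that $\Sigma\subset|n(L-\zeta F)|$ is
movable, with $\zeta>\sigma-2\geq 1$. Let $Z$ be its self-intersection.
From $(Z\cdot L^{M-1})\geq 0$ we get $2\zeta\leq h\leq a_X+b_X/2$.
Hence $(a_X,b_X)$ is $(3,0)$ or $(2,1)$, and $2<h\leq 3$. Intersecting
$\Sigma$ with a divisor in $|L-a_NF|$ and with $L^{M-1}$ gives
$\zeta+a_N\leq h$. Therefore $a_{N-1}=a_N=1$.

The last two fiber coordinates now span a pencil in $|L-F|$. By Lemma
2.1 (ii) below, its base scheme $Z_0$ meets each fiber in a normal
complete intersection of codimension two, so $Z_0$ is irreducible. The
class $\xi=(L-(h-2)F)\cdot L^{M-2}$ vanishes on $Z_0$. It is
non-negative on every other subvariety of codimension two, since
$h-2\leq 1$. But $(Z\cdot\xi)=2n^2d(1-\zeta)<0$, a contradiction.
Q.E.D. for the proposition.

{\bf Example 0.1.} Let $k=1$, $M\geq 21$ and
$$
V=\Big\{\sum_{i=0}^{M+1}g_i(t)\,x_i^{M+1}=0\Big\}\subset\PP^1\times\PP,
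$$
where the $g_i$ are binary forms of degree $b\geq 3$ whose product has
simple zeros. Then $V$ is smooth and birationally superrigid, although
every fiber is a Fermat hypersurface or a cone.

Near a general fiber $\{t=0\}$ the family is analytically trivial, and
the Fermat hypersurface has a hyperplane section with a point $o$ of
multiplicity $M+1$. Truncating the equation of that section modulo
$t^{M+1}$, we see that for $l\gg 0$ the divisors in $|-K_V+lF|$ of
multiplicity at least $M+1$ at $o$ form a movable system. The blow up
of $o$ has discrepancy $M$, so it is a maximal singularity of this
system. Thus Theorem 1 cannot be proved by excluding all maximal
singularities.\vspace{0.3cm}

{\bf 0.4. The method and its sources.} The reduction of superrigidity
to an inequality summed over the fibers is due to Pukhlikov [9]. The
new step is Theorem 2, which bounds this sum without using the
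self-intersection of the linear system on $V$. It rests on Fujita's
semipositivity theorem [10]. The device of bounding the minimal slope
of a direct image in terms of itself is Viehweg's [11]; related
arguments for families of Fano varieties appear in [12].

The estimates on the fibers in Sec. 2 adapt Zhuang's method [5] (Nadel
vanishing and colengths of ideals) to a singular fiber of a smooth
variety. They also use Suzuki's multiplicity bound [4], the inequality
of de Fernex, Ein and Musta\c{t}\u{a} [13], and de Fernex's idea [3] of
doubling the movable boundary.


\section{Proof of birational superrigidity}

We first state an inequality for maximal singularities on a general
Fano fiber space (Theorem 2). We then deduce Theorem 1 from it and from
two estimates on the fibers, which are established in Sec. 2. The
section ends with the proof of Theorem 2.\vspace{0.3cm}

{\bf 1.1. The method of maximal singularities.} Here and in Sec. 1.3,
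$\pi\colon V\to\PP^1$ is any morphism of a smooth projective variety
with normal connected fibers, such that $-K_F$ is ample and free on a
general fiber $F$. Write
$$
{\cal E}=\pi_*\OO(-K_V)=\bigoplus_{j=0}^N\OO(e_j),\qquad
e_0\geq e_1\geq\dots\geq e_N,
$$
and let $e(V)=e_1$ be the second largest of these degrees.

Let $\Sigma\subset|-nK_V+lF|$ be a movable system, where $n\geq 1$ and
$l\in{\mathbb Z}$. For a prime divisor $E$ over $V$, let $a(E)$ be its
discrepancy and put $\nu(E)=\frac1n\ord_E\Sigma$. The divisor $E$ is a
{\it maximal singularity} if $\nu(E)>a(E)$. Singularities of a pair
formed with a linear system are always measured by its base ideal.

We call $E$ {\it vertical} if its center lies in a fiber $F_t$. In that
case put
$$
r(E)=\ord_EF_t,\qquad
\lambda(E)=\frac{\nu(E)-a(E)}{r(E)},\qquad
u(E)=\frac1N\sup\sum_{j=0}^N\ord_E x_j .
$$
The supremum is over all bases $x_0,\dots,x_N$ of ${\cal E}$ near $t$,
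regarded as sections of $\OO(-K_V)$ near $F_t$.

{\bf Theorem 2.} {\it Let $0<\kappa<1$, and assume that
$(F,\frac{1+\kappa}{n}\Sigma|_F)$ is log canonical for a general fiber
$F$. Let ${\cal M}$ be a finite, possibly empty, set of vertical
divisors over $V$ with centers in pairwise distinct fibers and with
$u(E)<\infty$. Then}
\begin{equation}\label{main}
(1+\kappa)\Big(\sum_{E\in{\cal M}}\lambda(E)-\frac ln\Big)+
\sum_{E\in{\cal M}}\frac{\kappa\,(a(E)-u(E))+r(E)-1}{r(E)}
\leq 2+\kappa\, e(V).
\end{equation}
\vspace{0.1cm}

{\bf 1.2. Proof of Theorem 1.} Now let $V$ be as in Theorem 1. Put
$$
m_1=M-k,\qquad m_2=M-2k+1,
$$
$$
p=\Big\lfloor\frac{6k}{5}\Big\rfloor+3,\qquad
q=\Big\lfloor\frac{12k}{5}\Big\rfloor+6,\qquad
\kappa=\frac{m_2-q}{m_2+q}.
$$
The next two propositions are proved in Sec. 2.4.

{\bf Proposition 1.1.} {\it Let $F$ be a smooth Fano complete
intersection and $\Sigma_F\subset|-nK_F|$, $n\geq 1$, a movable system.
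Then $(F,\frac{1+\kappa}{n}\Sigma_F)$ is log canonical and
$(F,\frac1n\Sigma_F)$ is canonical.}

{\bf Proposition 1.2.} {\it Let $E$ be a vertical maximal singularity
of a movable system on $V$, and $A=a(E)+1$. Then}
$$
A\geq m_1,\qquad r(E)<1+\frac{p}{m_1}A,\qquad u(E)\leq\frac{3A}{N}.
$$

Together with Theorem 2 they give the following statement.

{\bf Proposition 1.3.} {\it Assume that the $K$-condition holds or that
$M\geq 7k+21$. Let $\Sigma\subset|-nK_V+lF|$, $n\geq 1$, be movable,
and let $\widetilde\Sigma$ be its strict transform on a smooth
projective model $\varphi\colon\widetilde V\to V$. Then
\begin{equation}\label{dec}
K_{\widetilde V}+\frac1n\widetilde\Sigma\sim_{\QQ}\gamma\,\varphi^*F+\Gamma,
\end{equation}
where $\Gamma$ is effective and its components dominating $\PP^1$ are
$\varphi$-exceptional. Moreover, either $\gamma>0$, or $\gamma=l/n$ and
all of $\Gamma$ is $\varphi$-exceptional.}

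{\bf Proof.} The first two summands of ${\cal E}$ give a pencil in
$|-K_V-e(V)F|$. It is movable, because the section given by the second
summand vanishes on no fiber and hyperplane sections of a general fiber
are irreducible. So the $K$-condition implies $e(V)\leq 0$. In any
case, by Proposition 1.1 we may apply (\ref{main}) to this pencil with
${\cal M}=\emptyset$, and we get $e(V)\leq 2$.

Put $\bar e=0$ if the $K$-condition holds and $\bar e=2$ otherwise.
Thus $e(V)\leq\bar e$. We claim that
\begin{equation}\label{num}
\kappa\,\big(m_1-4-\bar e\,(p+1)\big)\geq p+2 .
\end{equation}
The right hand side is at most $(6k+25)/5$. For $\bar e=0$,
$M\geq 6k+15$ and for $\bar e=2$, $M\geq 7k+21$, the left hand side is
at least
$$
\frac{4k+25}{16k+55}\,(5k+11)\qquad\mbox{and}\qquad
\frac{13k+80}{37k+140}\cdot\frac{18k+45}{5},
$$
respectively. After clearing denominators, the two required
inequalities become $4k^2+115k\geq 0$ and $12k^2+260k+100\geq 0$.

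Let $E$ be a vertical maximal singularity; we drop $E$ from the
notation. Proposition 1.2 gives $1\leq A/m_1$, $u\leq 3A/m_1$ and
$r<(p+1)A/m_1$. By (\ref{num}),
$$
\kappa\,(a-u-\bar e\,r)\geq
\kappa\,\big(m_1-4-\bar e\,(p+1)\big)\frac{A}{m_1}\geq
(p+2)\frac{A}{m_1}>r+1 .
$$
In other words,
\begin{equation}\label{term}
\frac{\kappa\,(a-u)+r-1}{r}>2+\kappa\,\bar e .
\end{equation}

Summing over the $\varphi$-exceptional divisors, we have
$$
K_{\widetilde V}+\frac1n\widetilde\Sigma\sim_{\QQ}
\frac ln\,\varphi^*F+\sum(a(E)-\nu(E))E .
$$
By Proposition 1.1, every divisor with a negative coefficient here is
vertical. If there is no such divisor, we are done. Otherwise, in each
fiber of $\widetilde V$ that contains a maximal singularity choose one,
$E_t$, with the largest value of $\lambda$. Then (\ref{dec}) holds with
$$
\gamma=\frac ln-\sum_t\lambda(E_t),\qquad
\Gamma=\sum(a(E)-\nu(E))E+\sum_t\lambda(E_t)\,\varphi^*F_t\geq 0 .
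$$
Apply Theorem 2 to ${\cal M}=\{E_t\}$. By (\ref{term}), the second sum
in (\ref{main}) exceeds the right hand side. Hence $\gamma>0$. Q.E.D.
for the proposition.\vspace{0.2cm}

{\it Parts {\rm (ii)} and {\rm (iii)}.} Let $l\geq 0$. On every smooth
model the class $\widetilde\Sigma+nK_{\widetilde V}$ is
pseudoeffective. For $n\geq 1$ this is Proposition 1.3, and for $n=0$
it is trivial. For $\varepsilon>n$ the class $\Sigma+\varepsilon K_V$
is negative on the fibers, so $\widetilde\Sigma+\varepsilon
K_{\widetilde V}$ is not pseudoeffective. Thus the threshold equals $n$
on every model.\vspace{0.2cm}

{\it Part {\rm (i)}, sufficiency.} Assume the $K$-condition, and let
$\chi\colon V\dashrightarrow V'$ be a birational map to a Mori fiber
space $\pi'\colon V'\to S'$. Take a very ample system
$|-n'K_{V'}+\pi'^*R'|$ with $n'\geq 1$ and $R'$ ample. Let
$\Sigma\subset|-nK_V+lF|$ be its strict transform; then $l\geq 0$. On a
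common resolution $\varphi\colon\widetilde V\to V$,
$\psi\colon\widetilde V\to V'$ we have
\begin{equation}\label{dec2}
K_{\widetilde V}+\frac1{n'}\widetilde\Sigma\sim_{\QQ}
\frac1{n'}\psi^*\pi'^*R'+\Gamma' .
\end{equation}
Since $V'$ is terminal, $\Gamma'$ is effective and its components are
exactly the $\psi$-exceptional divisors. Thus the threshold of
$\widetilde\Sigma$ is $n'$, and so $n'=n$. We compare (\ref{dec}) with
(\ref{dec2}).

Suppose that $\gamma=0$. Then $\Gamma$ is $\varphi$-exceptional, so it
is the only effective $\QQ$-divisor in its class. Hence $S'$ is a point
and $\Gamma'=\Gamma$. Every $\psi$-exceptional divisor is then
$\varphi$-exceptional, which gives $1=\rho(V')\geq\rho(V)=2$, a
contradiction.

Thus $\gamma>0$. Consider the field generated by ratios of sections of
multiples of $K_{\widetilde V}+\frac1n\widetilde\Sigma$. It is
${\mathbb C}(\PP^1)$ by (\ref{dec}) and ${\mathbb C}(S')$ by
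(\ref{dec2}). So $\chi$ covers an isomorphism of the bases. On the
generic fiber of $\widetilde V$ the divisor $\Gamma$ is exceptional,
and we get $\Gamma'=\Gamma$ there as before. The generic fibers of $V$
and $V'$ both have class group of rank one, so on the generic fiber
$\varphi$ and $\psi$ contract the same divisors. Hence $\chi$ is an
isomorphism in codimension one between the generic fibers. Their
anticanonical classes are ample, so it is an
isomorphism.\vspace{0.2cm}

{\it Part {\rm (i)}, necessity.} This is a standard application of the
minimal model program. Let $\Sigma\subset|-nK_V+lF|$ be movable with
$l<0$. For a small rational $\varepsilon>0$ the class
$K_V+\frac{1+\varepsilon}{n}\Sigma$ is not pseudoeffective. Take a
smooth model on which $\widetilde\Sigma$ is free. Let
$B\sim_{\QQ}\frac{1+\varepsilon}{n}\widetilde\Sigma$ be a small
multiple of a general member of a large multiple of $\widetilde\Sigma$.

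The pair $(\widetilde V,B)$ is terminal and $K_{\widetilde V}+B$ is not
pseudoeffective. By [14, Corollary 1.3.3], a $(K+B)$-minimal model
program ends with an extremal fibration $V'\to S'$ on which
$-(K_{V'}+B')$ is relatively ample. The components of $B$ move and so
are not contracted. Hence $V'$ is terminal and $V'/S'$ is a Mori fiber
space. On the generic fiber of $V/\PP^1$, however, the class
$K_V+\varphi_*B$ is ample. So $V\dashrightarrow V'$ does not identify
the generic fibers. Q.E.D. for Theorem 1.\vspace{0.2cm}

{\bf Proof of Corollary 1.} Given a fibration $V\dashrightarrow S$ with
$\dim S\geq 1$, let $\Sigma$ be the pull back of a very ample system on
$S$. Suppose that $n\geq 1$. On a resolution of the map, the left hand
side of (\ref{dec}) restricts to the canonical class of a general fiber
over $S$, and the right hand side is effective. So the Kodaira
dimension of that fiber is non-negative. Therefore, if it is negative,
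$n=0$ and the fibration is $\pi$. The equality
$\mathop{\rm Bir}V=\mathop{\rm Aut}V$ follows from Theorem 1 (i) and
Proposition 3.1 below. Q.E.D. for the corollary.\vspace{0.3cm}

{\bf 1.3. Proof of Theorem 2.} For a vector bundle ${\cal G}$ on a
smooth projective curve $C$, let $\mu_{\min}({\cal G})$ be the least
slope of a non-zero quotient bundle. We use three standard facts:
$\mu_{\min}(S^j{\cal G})=j\mu_{\min}({\cal G})$; a bundle with
$\mu_{\min}>2g(C)-1$ is globally generated; and
$\mu_{\min}({\cal U})\leq\mu_{\min}({\cal G})$ for a subsheaf
${\cal U}\subset{\cal G}$ of full rank.

We also use the following form of Fujita's theorem [10], obtained from
it by taking a cyclic cover; see [11, Chapter 2].

\begin{quote}
(SP) {\it Let $f\colon Y\to C$ be a surjective morphism of a smooth
projective variety, with connected fibers. Let $\Lambda$ be a divisor
with $\Lambda\sim_{\QQ}P+B$, where $P$ is semiample and $B$ has simple
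normal crossing support and coefficients in $[0,1)$. Then
$f_*\OO(K_{Y/C}+\Lambda)$ has no quotient bundle of negative degree.}
\end{quote}

By continuity we may decrease $\kappa$ slightly. So we assume that
$\kappa$ is rational and that the pair on a general fiber is Kawamata
log terminal.\vspace{0.2cm}

{\it Step 1: base change.} Let $\delta$ be a positive integer divisible
by all $r(E)$, $E\in{\cal M}$. Take a cyclic cover
$\beta\colon C\to\PP^1$ of degree $\delta$, totally ramified over the
images of the divisors $E\in{\cal M}$. Let $o_E\in C$ be the
corresponding points. The variety $V_C=V\times_{\PP^1}C$ is normal and
Gorenstein. If $H$ is the pull back of $-K_V$, then $K_{V_C/C}+H$ is
the pull back of a divisor of degree $2\delta$ on $C$.

Fix $E\in{\cal M}$ and write $r=r(E)$, $a=a(E)$. At a general point of
$E$ choose analytic coordinates $z,z_1,\dots,z_M$ in which a local
parameter of the base is $t=z^r$. A generator of $\omega_{V/\PP^1}$
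pulls back to a unit times $z^{a+1-r}dz_1\wedge\dots\wedge dz_M$. With
$t=s^\delta$ on $C$, the normalized base change consists of the smooth
branches $z=\zeta s^{\delta/r}$, $\zeta^r=1$. Hence every divisor $E'$
over $V_C$ lying over $E$ satisfies
\begin{equation}\label{bc}
\ord_{E'}s=1,\qquad
\ord_{E'}|_{{\mathbb C}(V)}=\frac\delta r\ord_E,\qquad
a(E',V_C)=\frac\delta r(a+1-r).
\end{equation}

{\it Step 2: a bundle on $C$ and an upper bound for its slope.}
Rational sections of $\beta^*{\cal E}$ are rational sections of
$\OO(H)$. Let ${\cal G}\supset\beta^*{\cal E}$ be the sheaf that equals
$\beta^*{\cal E}$ away from the points $o_E$, and whose stalk at $o_E$
consists of the rational sections $x$ with $\ord_{E'}x\geq 0$ for all
$E'$ over $E$.

In the fiber of $\beta^*{\cal E}$ at $o_E$, let $\Phi^i$ be the space
of values of those local sections that have order at least $i$ along
all $E'$ over $E$. The length of ${\cal G}/\beta^*{\cal E}$ at $o_E$ is
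$\sum_{i\geq 1}\dim\Phi^i$. Averaging over the Galois group preserves
both the value at $o_E$ and the condition on the orders. So each vector
in $\Phi^i$ is the value of a local section $x$ of ${\cal E}$ with
$\frac\delta r\ord_Ex\geq i$.

Choose a basis of the fiber compatible with the filtration $\Phi$ and
lift it in this way. The definition of $u(E)$ then shows that the
length is at most $\delta Nu(E)/r(E)$. In particular, ${\cal G}$ is a
vector bundle.

Put $\mu=\mu_{\min}({\cal G})$. The projection
${\cal E}\to\bigoplus_{j\geq 1}\OO(e_j)$ defines a quotient bundle of
${\cal G}$ of rank $N$. Its degree is at most $\delta Ne(V)$ plus the
length of ${\cal G}/\beta^*{\cal E}$. Therefore
\begin{equation}\label{upper}
\mu\leq\delta\Big(e(V)+\sum_{E\in{\cal M}}\frac{u(E)}{r(E)}\Big).
\end{equation}

{\it Step 3: a lower bound for the slope.} Let $j$ be large and
divisible, and let $Q$ be a divisor on $C$ of degree $j(\mu-1)$. The
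bundle $S^j{\cal G}(-Q)$ is globally generated. Its sections give a
space of rational sections of $\OO(jH-Q)$ without base points on a
general fiber. They are regular away from the fibers over the points
$o_E$, and have non-negative order along all the divisors $E'$.

Take a log resolution $Y\to V_C$ of this space of sections and of the
pull back of $\Sigma$, on which all the $E'$ are divisors. Let
$f\colon Y\to C$ be the projection. Omitting pull backs from the
notation, we get
$$
H+\frac ln F\sim_{\QQ}P_1+B_1,\qquad H-\frac1jQ\sim_{\QQ}P_2+B_2 ,
$$
where $P_1,P_2$ are semiample and $B_1,B_2$ are the normalized fixed
parts. Note that $F$ comes from a divisor of degree $\delta$ on $C$.
The divisor $B_1$ is effective and has coefficient $\delta\nu(E)/r(E)$
at $E'$. The divisor $B_2$ lies in fibers of $f$. Its negative
components lie over the points $o_E$ and are different from the $E'$.

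Put $P=(1+\kappa)P_1+(1-\kappa)P_2$ and
$B=(1+\kappa)B_1+(1-\kappa)B_2$. Then
$$
2H-\lfloor B\rfloor\sim_{\QQ}P+\{B\}+f^*R,\qquad
\deg R=(1-\kappa)(\mu-1)-(1+\kappa)\frac{\delta l}{n},
$$
for a $\QQ$-divisor $R$ on $C$. Write $R=R_0+R_1$ with $R_0$ integral
and $0<\deg R_1\leq 1$. As $P+f^*R_1$ is semiample, (SP) applies to
$\Lambda=2H-\lfloor B\rfloor-f^*R_0$. It shows that the bundle
$$
{\cal U}=f_*\OO\big(H+K_{Y/V_C}-\lfloor B\rfloor\big)
$$
satisfies $\mu_{\min}({\cal U})\geq\deg R-1-2\delta$.

On a general fiber $K_{Y/V_C}-\lfloor B\rfloor$ is effective and
exceptional, because the pair there is Kawamata log terminal. So
${\cal U}$ has rank $N+1$. Away from the points $o_E$ we have
$B\geq 0$, and hence ${\cal U}\subset\beta^*{\cal E}$. By (\ref{bc}),
local sections of ${\cal U}$ vanish along every $E'$ over $E$ to order
at least
$$
h_E=\Big\lfloor(1+\kappa)\frac{\delta\,\nu(E)}{r(E)}\Big\rfloor-
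\frac{\delta}{r(E)}\big(a(E)+1-r(E)\big).
$$
Thus ${\cal U}\subset{\cal G}(-\sum h_Eo_E)$, and
$\mu-\sum h_E\geq\deg R-1-2\delta$. Substituting the value of $\deg R$,
we get
\begin{equation}\label{lower}
\kappa\mu\geq\sum_{E\in{\cal M}}h_E-(1+\kappa)\frac{\delta l}{n}-2\delta-2 .
\end{equation}

Combine (\ref{upper}) and (\ref{lower}), divide by $\delta$ and let
$\delta\to\infty$. Since
$$
\frac{h_E}{\delta}\to(1+\kappa)\lambda(E)+\frac{\kappa\,a(E)+r(E)-1}{r(E)},
$$
we obtain (\ref{main}). Q.E.D. for the theorem.


\section{Singularities of divisors near a fiber}

In this section we prove Propositions 1.1 and 1.2. Throughout,
$V/\PP^1$ is a smooth variety with a pencil of Fano complete
intersections and $H=-K_V$. For the standard properties of multiplier
ideals (restriction, inversion of adjunction, Nadel vanishing) see
[15, Chapter 9].\vspace{0.3cm}

{\bf 2.1. The fibers.} By adjunction, $H$ restricts to the hyperplane
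class on each fiber. By cohomology and base change, ${\cal E}$ has rank
$N+1$. For a given fiber $F=\{t=0\}$, a local basis of ${\cal E}$
embeds $\pi^{-1}(T)$ in $T\times\PP$, where $T$ is a small affine
neighborhood of $0$. There $V$ is given by $k$ equations $f_i(t,x)=0$
of degrees $d_i$ in $x$.

We use the following theorem of Suzuki [4, Proposition 2.1], which
extends bounds of Pukhlikov and Cheltsov.

\begin{quote}
(MB) {\it On a smooth complete intersection of codimension $k$ in a
projective space, let $Z$ be an effective cycle of codimension $j$,
rationally equivalent to $m$ times a linear section. Then the points of
multiplicity greater than $m$ on $Z$ form a set of dimension less than
$jk$.}
\end{quote}

{\bf Lemma 2.1.} {\it Let $F$ be any fiber.

{\rm (i)} The set $\Sing F$ is finite.

{\rm (ii)} Any $j<M$ linearly independent hyperplanes cut out on $F$ a
simple normal crossing divisor outside a closed set of dimension at
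most $j$.

{\rm (iii)} For $D\in|nH|_F|$, the smooth points of $F$ at which
$\mult D>n$ form a set of dimension at most $k$.}

{\bf Proof.} (i) The cokernel of the Jacobian map
$T_{\PP}|_F\to\bigoplus\OO_F(d_i)$ has support $\Sing F$. Since $V$ is
smooth, it is generated by the image of the section
$(\partial f_i/\partial t)$. Its restriction to a reduced curve in
$\Sing F$ would therefore be a trivial line bundle. This is impossible
for a quotient of an ample bundle.

(ii) A general hyperplane section $F'=F\cap\Pi$ is smooth by (i). Its
conormal variety is $\PP(\bigoplus\OO_{F'}(d_i-1))$. The map from it to
the dual space of $\Pi$ is finite, since the tautological class is
ample. So the points at which some hyperplane of the given linear span
is tangent to $F'$ form a set of dimension at most $j-1$. The
corresponding set on $F$, together with $\Sing F$, has dimension at
most $j$. At any other point, those of the given forms that vanish have
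independent differentials.

(iii) Apply (MB) to $D|_{F'}$. Q.E.D. for the lemma.

By (i), all fibers are normal and irreducible. The Lefschetz theorem on
a general fiber now gives
$\mathop{\rm Pic}V={\mathbb Z}K_V\oplus{\mathbb Z}F$, and $V$ satisfies
the assumptions of Sec. 1.1.\vspace{0.3cm}

{\bf 2.2. An estimate for log canonical thresholds.} We begin with a
count of monomials, along the lines of [5,13].

{\bf Lemma 2.2.} {\it Let $\mathfrak b$ be an ideal of finite colength
at a smooth point of an $m$-dimensional variety, and let $i\geq 1$ be
an integer. If $\lct(\mathfrak b)<m/i$, then the colength of
$\mathfrak b$ is at least $\frac1m\binom{m+i}{i}$.}

{\bf Proof.} Passing to an initial ideal preserves the colength and
does not increase the threshold. So we may assume that $\mathfrak b$ is
monomial. By Howald's theorem [15, Theorem 9.3.27], the point
$(i/m,\dots,i/m)$ lies outside its Newton polyhedron.

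Let ${\mathbb Z}/m$ permute the variables cyclically. The exponents in
the orbit of a monomial of degree $j\leq i$ have barycenter
$(j/m,\dots,j/m)$, which is also outside the polyhedron. Hence each
such orbit contains a monomial not in $\mathfrak b$. There are at least
$\frac1m\binom{m+i}{i}$ of these orbits. Q.E.D. for the lemma.

{\bf Proposition 2.1.} {\it Let $F$ be a fiber and let $\theta,w,i$ be
positive integers with $m=M-w\geq 1$. Let
$\Delta\sim_{\QQ}\theta H$ be an effective $\QQ$-divisor on
$\pi^{-1}(T)$, not containing $F$. Assume that $F$ is smooth and
$(F,\Delta|_F)$ is log canonical outside a closed set $W$ of dimension
at most $w$, and that
\begin{equation}\label{count}
\binom{m+i}{i}>m\binom{N+\theta-1}{w+\theta-1}.
\end{equation}
Then every divisor $E$ over $V$ whose center meets $F$ satisfies}
$$
\ord_E(\Delta+F)\leq\Big(1+\frac im\Big)(a(E)+1).
$$

{\bf Proof.} Suppose that $E$ violates the inequality, and let $x\in F$
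lie on its center. For a small rational $\varepsilon>0$ put
$\Delta'=(1-\varepsilon)(\Delta+F)$, and let ${\cal J}$ be the
multiplier ideal of $\Delta'$. Then
$$
\ord_E{\cal J}>\ord_E\Delta'-(a(E)+1)>\frac im(a(E)+1),
$$
so $\lct_x({\cal J})<m/i$. By inversion of adjunction, ${\cal J}$ is
trivial along $F\setminus W$.

Let $\Pi\subset\PP$ be a general linear subspace of codimension $w$
through $x$. Put $Y=V\cap(T\times\Pi)$ and $G=F\cap\Pi$. The projection
of $V$ to $\PP$ has rank at least $M$ at $x$, so $Y$ is smooth at $x$.
At the other points of $G$ it is smooth by Bertini's theorem.

The multiplier ideal ${\cal J}_Y$ of $\Delta'|_Y$ is contained in
${\cal J}\OO_Y$, with equality outside $T\times\{x\}$. As $W\cap\Pi$ is
finite, we may shrink $T$ so that $Y$ is smooth and the subscheme
defined by ${\cal J}_Y$ is finite over $T$.

Put $j=w+\theta-1$. Over $T$ we have $K_Y\equiv(w-1)H$, so
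$jH-K_Y-\Delta'|_Y$ is relatively ample. Nadel vanishing gives
$H^1(Y,{\cal J}_Y(jH))=0$. Hence the sections of $\OO_Y(jH)$ map onto
those of $(\OO_Y/{\cal J}_Y)(jH)$, and therefore onto
$\OO_{Y,x}/({\cal J}_Y,t)$. The last map factors through
$H^0(G,\OO(j))$. Since $G$ is a complete intersection of positive
dimension in $\Pi=\PP^{N-w}$, we get
\begin{equation}\label{length}
\dim\OO_{Y,x}/({\cal J}_Y,t)\leq\binom{N-w+j}{j}=
\binom{N+\theta-1}{w+\theta-1}.
\end{equation}

The variety $G$ may be singular at $x$, so we perturb it. Let $z$ be
one of the local coordinates on $Y$ at $x$. For a general constant
$\tau$, the germ $S=\{t+\tau z=0\}\subset Y$ is smooth of dimension
$m$. By upper semicontinuity in $\tau$, the colength of
$\mathfrak b={\cal J}_Y\OO_{S,x}$ is still bounded by the right hand
side of (\ref{length}). On the other hand,
$\mathfrak b\subset{\cal J}\OO_{S,x}$, so
$\lct(\mathfrak b)\leq\lct_x({\cal J})<m/i$. Lemma 2.2 now contradicts
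(\ref{count}). Q.E.D. for the proposition.\vspace{0.3cm}

{\bf 2.3. The numerical conditions.} We use the numbers $m_1,m_2,p,q$
of Sec. 1.2. Since $M\geq 6k+15$,
$$
m_1\geq 5k+15\geq 4p,\qquad m_2\geq 4k+16\geq\frac53\,q .
$$

{\bf Lemma 2.3.} {\it The inequality {\rm (\ref{count})} holds for the
following triples $(\theta,w,i)$:}
$$
{\rm (a)}\ (1,k,p);\qquad {\rm (b)}\ (2,2k-1,q);\qquad
{\rm (c)}\ (k,k,m_1).
$$

{\bf Proof.} (a) Here $m=m_1$. The ratio of the two sides of
(\ref{count}) is
$$
\frac1m\prod_{j=1}^k\frac{m+j}{m+k+j}\prod_{j=k+1}^p\frac{m+j}{j}>
\frac1{k+1}\Big(\frac56\Big)^k5^{\,p-k-1}.
$$
We have $p-k-1\geq(k+6)/5$, $5^{6/5}>6.8$ and
$\frac56\cdot 5^{1/5}>1.149$. So the ratio exceeds
$6.8\,(1+0.149k)/(k+1)>1$.

(b) Here $m=m_2$, and the ratio is
$$
\frac1m\prod_{j=1}^k\frac{m+j}{m+2k+j}\prod_{j=2k+1}^q\frac{m+j}{j}>
\frac1{2k+1}\Big(\frac{10}{21}\Big)^{k/2}\Big(\frac83\Big)^{q-2k-1}.
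$$
For the first product we used $m\geq 4k$ and the fact that
$\log\frac{4+y}{6+y}$ is increasing and concave on $[0,1]$. We have
$q-2k-1\geq(2k+21)/5$, $(8/3)^{21/5}>60$ and
$(10/21)^{1/2}(8/3)^{2/5}>\exp(1/50)$. As $\exp y>2.7y$, the ratio
exceeds $3k/(2k+1)\geq 1$.

(c) Here $m=m_1$. The left hand side of (\ref{count}) is at least
$4^m/(2m)$, and the right hand side is at most $m\,2^{m+3k-1}$. It
remains to note that $2^{m-3k}\geq 2^{2m/5+9}>m^2$. Q.E.D. for the
lemma.\vspace{0.3cm}

{\bf 2.4. The estimates on the fibers.}

{\bf Proof of Proposition 1.1.} Choose a pencil without fixed
components in $\Sigma_F$. Let $D_1,D_2$ be general members of it and
$Z=D_1\cap D_2$ its base scheme. By (MB), the set $W$ of points with
$\mult_xZ>n^2$ has dimension at most $2k-1$.

Let $x\in Z\setminus W$. On a general surface through $x$, the ideal of
$Z$ has multiplicity $\mult_xZ\leq n^2$. An ideal of finite colength
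and multiplicity $\mu$ on a smooth surface has threshold at least
$2/\sqrt\mu$ [13, Theorem 0.1]. By inversion of adjunction, the ideal
of $Z$ on $F$ has threshold at least $2/n$ at $x$. Hence, for
$\Delta=\frac1n(D_1+D_2)$, the pair $(F,\Delta)$ is log canonical
outside $W$.

Let $E$ be a divisor over $F$. Put $A=a(E)+1$ and
$\nu=\frac1n\ord_E\Sigma_F$. Apply Proposition 2.1 and Lemma 2.3 (b) to
$F\times\PP^1$, $\Delta\times\PP^1$ and $E\times\PP^1$. We get
$$
\nu\leq\frac12\ord_E\Delta\leq\frac{m_2+q}{2m_2}\,A=\frac{A}{1+\kappa},
$$
which is the first claim.

Now let $E$ be exceptional. If its center is not contained in $W$, then
$\nu\leq A/2\leq A-1$. Otherwise the center has codimension at least
$m_2$, so $A\geq m_2$ and $\nu\leq A-(m_2-q)/2\leq A-1$. Q.E.D. for the
proposition.\vspace{0.2cm}

{\bf Proof of Proposition 1.2.} Let $F$ be a fiber and $D\sim nH$ an
effective divisor near $F$, not containing $F$. A $\QQ$-divisor is log
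canonical at a smooth point where its multiplicity is at most 1. So
Lemma 2.1 (iii), Lemma 2.3 (a) and Proposition 2.1 give
\begin{equation}\label{lin}
\frac1n\ord_ED+r(E)\leq\Big(1+\frac{p}{m_1}\Big)(a(E)+1)
\end{equation}
for every divisor $E$ with center in $F$.

Now let $E$ be the given maximal singularity and $D$ a general member
of the system. Then $\frac1n\ord_ED>A-1$, and (\ref{lin}) gives
$r(E)<1+pA/m_1$.

The pair $(V,\frac1nD)$ is not canonical along the center of $E$, so
$\mult D>n$ there. By Lemma 2.1 (i) and (iii), the center has dimension
at most $k$. Hence $A\geq M+1-k>m_1$.

Finally, let $x_0,\dots,x_N$ be a local basis of ${\cal E}$, and let
$x$ be a point of the center. We may assume that $x_0(x)\neq 0$. The
functions $x_j/x_0$ embed $F$ near $x$. So, after renumbering,
$x_1/x_0,\dots,x_M/x_0$ have independent differentials on $V$ at $x$.
The divisor $\{x_0\cdots x_M=0\}$ then has normal crossings at $x$,
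whence
$$
\ord_E(x_0\cdots x_M)\leq A .
$$
To the product of the remaining $k$ coordinates apply Lemma 2.1 (ii),
Lemma 2.3 (c) and Proposition 2.1. This gives
$$
\ord_E(x_{M+1}\cdots x_N)\leq 2A .
$$
Thus $Nu(E)\leq 3A$. Q.E.D. for the proposition.


\section{Related results}

{\bf 3.1. Uniqueness of the smooth model.} The next fact was used in
Corollary 1. For results of this kind on hypersurfaces see [16]. The
argument by log canonical thresholds is modelled on Park's argument for
del Pezzo fibrations [17].

{\bf Proposition 3.1.} {\it Let $V/\PP^1$ and $V'/\PP^1$ be smooth
varieties with pencils of Fano complete intersections of the same type,
with $M\geq 6k+15$. Then every isomorphism of their generic fibers over
${\mathbb C}(\PP^1)$ extends to an isomorphism $V\to V'$.}

{\bf Proof.} The anticanonical classes are relatively ample, so it is
enough to show that the map is an isomorphism in codimension one.
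Suppose that the fibers $F$ and $F'$ over $t=0$ define different
valuations. Then $a=a(F',V)$ and $a'=a(F,V')$ are positive integers.

Take a section $x$ of $\OO(-K_{V'})$ near $F'$ that does not vanish
identically on the center of $F$. As a rational anticanonical section
on a common resolution, it has order $0$ along $F'$ and order $-a'$
along $F$. So $t^{a'}x$ defines, near $F$, an effective anticanonical
divisor $D$ on $V$ that does not contain $F$, and $\ord_{F'}D=a+a'$.

We have $r(F')=1$ and $m_1\geq 4p$. Hence (\ref{lin}) gives
$a'\leq(a+1)/4$. By symmetry $a\leq(a'+1)/4$. These two inequalities
are incompatible. Q.E.D. for the proposition.\vspace{0.3cm}

{\bf 3.2. Smaller dimensions.} The values of $p$ and $q$ were chosen to
work for all $k$ at once. The proofs of Theorem 1 (i), (ii) and
Corollary 1 use only the three inequalities of Lemma 2.3, the
inequality (\ref{num}) with $\bar e=0$, and the bounds $m_1\geq 4p$ and
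$m_2\geq q+2$. For $k=1,2,3$ one may instead take
$$
(p,q)=(3,4),\quad (4,7),\quad (5,9),
$$
respectively. Direct substitution shows that all these conditions then
hold for $6k+9\leq M\leq 6k+14$. So for $k\leq 3$ those statements are
valid for $M\geq 6k+9$.

The argument does not reach $M=2k+1$. There the set $W$ in the proof of
Proposition 1.1 is allowed to have codimension two, and (\ref{count})
cannot be satisfied with $q<m_2$.

\section*{References}
{\small

\noindent 1. Pukhlikov A.V., Birational geometry of algebraic varieties
with a pencil of Fano complete intersections, Manuscripta Math.
{\bf 121} (2006), 491--526, arXiv:math/0511090.\vspace{0.2cm}

\noindent 2. Pukhlikov A.V., Birationally rigid Fano complete
intersections, J. Reine Angew. Math. {\bf 541} (2001),
55--79.\vspace{0.2cm}

\noindent 3. de Fernex T., Birationally rigid hypersurfaces, Invent.
Math. {\bf 192} (2013), 533--566; erratum, {\bf 203} (2016),
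675--680.\vspace{0.2cm}

\noindent 4. Suzuki F., Birational rigidity of complete intersections,
Math. Z. {\bf 285} (2017), 479--492, arXiv:1507.00285.\vspace{0.2cm}

\noindent 5. Zhuang Z., Birational superrigidity and K-stability of
Fano complete intersections of index one (with an appendix written
jointly with C. Stibitz), Duke Math. J. {\bf 169} (2020), 2205--2229,
arXiv:1802.08389.\vspace{0.2cm}

\noindent 6. Pukhlikov A.V., Birationally rigid Fano fibre spaces. II,
Izvestiya: Mathematics {\bf 79} (2015), 809--837,
arXiv:1407.0687.\vspace{0.2cm}

\noindent 7. Pukhlikov A.V., Birational geometry of varieties, fibred
into complete intersections of codimension two,
arXiv:2101.10830.\vspace{0.2cm}

\noindent 8. Pukhlikov A.V., Birationally rigid Fano-Mori fibre spaces,
arXiv:2305.16219.\vspace{0.2cm}

\noindent 9. Pukhlikov A.V., Birational automorphisms of
three-dimensional algebraic varieties with a pencil of del Pezzo
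surfaces, Izvestiya: Mathematics {\bf 62} (1998),
115--155.\vspace{0.2cm}

\noindent 10. Fujita T., On K\"ahler fiber spaces over curves, J. Math.
Soc. Japan {\bf 30} (1978), 779--794.\vspace{0.2cm}

\noindent 11. Viehweg E., Quasi-projective moduli for polarized
manifolds, Springer, 1995.\vspace{0.2cm}

\noindent 12. Codogni G. and Patakfalvi Zs., Positivity of the CM line
bundle for families of K-stable klt Fano varieties, Invent. Math.
{\bf 223} (2021), 811--894.\vspace{0.2cm}

\noindent 13. de Fernex T., Ein L. and Musta\c{t}\u{a} M.,
Multiplicities and log canonical threshold, J. Algebraic Geom. {\bf 13}
(2004), 603--615.\vspace{0.2cm}

\noindent 14. Birkar C., Cascini P., Hacon C. and McKernan J.,
Existence of minimal models for varieties of log general type, J. Amer.
Math. Soc. {\bf 23} (2010), 405--468.\vspace{0.2cm}

\noindent 15. Lazarsfeld R., Positivity in algebraic geometry. II,
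Springer, 2004.\vspace{0.2cm}

\noindent 16. Pukhlikov A.V., Fiberwise birational correspondences,
Math. Notes {\bf 68} (2000), no. 1.\vspace{0.2cm}

\noindent 17. Park J., Birational maps of del Pezzo fibrations, J.
Reine Angew. Math. {\bf 538} (2001), 213--221.

}

\end{document}
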